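\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\newcommand{\mtsp}{\textsc{Max TSP}\xspace}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{An ETH-Tight Algorithm for Max TSP in the Euclidean Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm which takes $n$ points of the Euclidean plane and finds a longest tour through them in time $2^{O(\sqrt{n\log n})}$. To our knowledge, no running time $2^{O(n^c)}$ with $c<1$ was known.

The complexity of this task is Problem~49 of The Open Problems Project. It was left open when the problem was shown to be polynomial for polyhedral norms and NP-hard in $\mathbb R^3$ [Barvinok, Fekete, Johnson, Tamir, Woeginger, Woodroofe; JACM '03]. We start from the moving-needle argument devised for cliques of unit balls [Bonamy, Bonnet, Bousquet, Charbit, Thomass\'e; FOCS '18]. It leads to a drawing of a longest tour in the projective plane with linearly many crossings. We then show that this drawing has separators with short descriptions.

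The unusual exponent is the right one. We encode a 3-SAT formula with $m$ clauses by $O(m^2/\log m)$ points, so that time $2^{o(\sqrt{n\log n})}$ would contradict the Exponential Time Hypothesis. Under that hypothesis, longest tours in the plane are strictly harder to find than shortest ones.
\end{abstract}

\section{Introduction}

In the \emph{Maximum Traveling Salesman Problem} (\mtsp), one looks for a longest Hamiltonian cycle through a set of cities. With arbitrary weights, this is the usual TSP up to a change of sign. With geometric distances, the two problems behave very differently. A shortest tour in the plane does not cross itself, which is why separator theorems apply to it. A longest tour can have quadratically many crossings, and every line which halves the cities can cut linearly many of its edges. In this paper we show that separators apply all the same, once the tour is drawn in the right way, and we determine the best running time that one can hope for.

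\paragraph*{Previous results.}
Shortest tours in the plane can be found in time $n^{O(\sqrt n)}$ by enumerating separators, see for instance Hwang \emph{et al.}~\cite{HCL}. De Berg \emph{et al.}~\cite{BBKK} improved this to $2^{O(\sqrt n)}$, which is optimal under the Exponential Time Hypothesis (ETH)~\cite{framework}.

For longest tours, Serdyukov and Barvinok obtained approximation schemes in every fixed dimension (see~\cite{Barvinok,BFJTWW}). Barvinok \emph{et al.}~\cite{BFJTWW} solved \mtsp in time $O(n^{f-2}\log n)$ when the unit ball of the norm is a fixed polytope with $f$ facets. They also proved that the Euclidean problem is NP-hard in $\mathbb R^3$, and conjectured that it is NP-hard in the plane. The complexity of the planar Euclidean case is Problem~49 of The Open Problems Project~\cite{TOPP}. We know of no earlier exact algorithm for this case apart from those which work for arbitrary weights, such as the dynamic program of Held and Karp~\cite{HK}.

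Our starting point concerns a different problem. Bonamy \emph{et al.}~\cite{BBBCT} proved that the complement of a unit ball graph has no two disjoint odd cycles without an edge between them. They move a needle along each cycle. On an odd cycle the needle comes back reversed, so at some point the two needles are parallel. Two parallel needles are opposite sides of a convex quadrilateral, and comparing these sides with the diagonals gives a contradiction.

\paragraph*{Our results.}
Our main result is the following algorithm. The model of computation is specified in Section~\ref{sec:prelim}.

\begin{restatable}{theorem}{thmalgo}\label{thm:algo}
\mtsp on $n$ points of the Euclidean plane can be solved deterministically in time $2^{O(\sqrt{n\log n})}$.
\end{restatable}

It relies on a counterpart for tours of the obstruction of~\cite{BBBCT}. We attach a moving needle to each edge, and say that two edges \emph{clash} if their needles can become parallel.

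\begin{restatable}{theorem}{thmouter}\label{thm:outer}
On a planar point set in general position, the clashes between the edges of a longest tour form an outerplanar graph.
\end{restatable}

One might expect the factor $\sqrt{\log n}$ in Theorem~\ref{thm:algo} to be removable, as the logarithm was for shortest tours. Under the ETH, it is not.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
There is a polynomial-time reduction from 3-SAT with $m$ clauses to \mtsp on $O(m^2/\log m)$ points of the Euclidean plane, with polynomially bounded integer coordinates. Hence \mtsp in the plane cannot be solved in time $2^{o(\sqrt{n\log n})}$, unless the ETH fails.
\end{restatable}

This statement contains the hardness conjectured in~\cite{BFJTWW}. Its purpose, however, is the subquadratic number of points, which is what matches Theorem~\ref{thm:algo}. We now outline the two bounds.

\paragraph*{Separators with short descriptions.}
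The directions taken by the needles draw the tour in the projective plane. By Theorem~\ref{thm:outer}, this drawing has $O(n)$ crossings, and thus separators of size $O(\sqrt n)$. But the drawing is unknown, and guessing such a separator costs $\sqrt n\log n$ bits. We therefore accept larger separators which are cheaper to guess. We sort the edges by slope and cut the list into $O(n/k)$ blocks, so that the endpoints of a block lie in a set of $O(k)$ points described by $O(\log n)$ bits. There are separators made of $O(\sqrt{n/k})$ blocks. For $k=\log n$, their size and their description length are both $O(\sqrt{n\log n})$.

\paragraph*{Sending a number across many wires.}
Planar reductions usually spend one gadget for each crossing of two bits. We build a row of cities which can slide by an amount $s$ without disturbing the wires that cross it. The row carries the $\Theta(\log m)$ bits of $s$ across $m$ wires, and uses only $O(m)$ cities.

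\paragraph*{Organization.}
Section~\ref{sec:prelim} contains the definitions and the results that we quote. Theorem~\ref{thm:outer} is proved in Section~\ref{sec:needles}, Theorem~\ref{thm:algo} in Section~\ref{sec:algo}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:remarks} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Tours and model of computation.}
The input is a set $P$ of $n\ge3$ points with rational coordinates. An \emph{edge} is a pair $ab$ of points, of length $|ab|$. A \emph{tour} is a Hamiltonian cycle on $P$, seen as a set of edges. Running times omit factors polynomial in the input size.

As is customary for exact Euclidean TSP, we assume that sums of distances can be compared exactly. Without this assumption, our algorithm run on rounded distances finds a tour within an additive $2^{-B}$ of the optimum, with an overhead polynomial in $B$. The reduction of Theorem~\ref{thm:lower} has an additive gap of $1$, so the two bounds also match in that setting.

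\paragraph*{General position.}
A \emph{connecting line} is a line through two points of $P$. We say that $P$ is in \emph{general position} if (i) no three points are collinear, (ii) no two connecting lines are parallel, (iii) no three connecting lines meet outside $P$, and (iv) distinct intersection points of connecting lines have distinct ordinates. In particular, no edge is horizontal.

\paragraph*{Needles.}
Place $P$ in the plane $z=1$ of $\mathbb R^3$, and let $O$ be the origin. The \emph{needle} of $ab$ has its tail sliding on the segment $Oa$ and its head sliding on $Ob$. Its directions form the short great-circle arc from the direction of $b$ to that of $-a$. The lines through $O$ with these directions meet the plane $z=1$ in the line $ab$ minus the open segment $ab$. This set consists of two closed rays, one going up and one going down, that we call the \emph{rays of $ab$}. Their \emph{apexes} are $a$ and $b$.

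Two edges \emph{clash} if a ray of one meets a ray of the other. Under (i) and (ii), this happens exactly when they share an endpoint or are opposite sides of a convex quadrilateral. Pairs of the second kind are well studied in extremal geometric graph theory~\cite{KL,Valtr}. The \emph{clash graph} of a tour has the edges of the tour as vertices, and joins those which clash. A tour is \emph{tame} if its clash graph is outerplanar.

\paragraph*{Graph-theoretic tools.}
An outerplanar graph on $h$ vertices has at most $2h$ edges, is $3$-colorable, and has an orientation with out-degrees at most $2$. A graph on $h$ vertices which embeds in the projective plane has pathwidth $O(\sqrt h)$. This follows by applying recursively the separator theorem of Alon, Seymour and Thomas~\cite{AST}. We also need a counting result.

\begin{theorem}[Ajtai, Chv\'atal, Newborn, Szemer\'edi~\cite{ACNS}]\label{thm:acns}
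A drawing in the plane of a simple graph on $h$ vertices has $2^{O(h)}$ crossing-free subgraphs.
\end{theorem}

\paragraph*{The Exponential Time Hypothesis.}
By the Sparsification Lemma~\cite{IPZ}, the ETH implies that 3-SAT with $m$ clauses cannot be solved in time $2^{o(m)}$.

\section{The needles of a longest tour}\label{sec:needles}

In~\cite{BBBCT}, one pair of parallel needles is already contradictory. For us it is not, because replacing two sides of a quadrilateral by its diagonals may split the tour. Two interleaved replacements, however, form the classical double-bridge move. Klein and Marx~\cite{KM} used exchanges of four edges in a related way, to bound treewidth for shortest tours in planar graphs.

\thmouter*

\begin{proof}
Let $v_1v_2\dots v_n$ be a longest tour and let $e_i:=v_iv_{i+1}$, with indices modulo $n$. Suppose that $e_i$ and $e_j$ clash and have no common endpoint. They are opposite sides of a convex quadrilateral, whose diagonals have total length greater than $|e_i|+|e_j|$. The diagonals are not $v_iv_j$ and $v_{i+1}v_{j+1}$, since substituting these for $e_i$ and $e_j$ gives a tour. Therefore
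\begin{equation}\label{eq:swap}
|v_iv_{j+1}|+|v_jv_{i+1}|>|e_i|+|e_j|.
\end{equation}
Put $e_1,\dots,e_n$ in this order on a circle and draw the clashes as chords. If two chords cross, there are $i<k<j<\ell$ such that \eqref{eq:swap} holds for both $(i,j)$ and $(k,\ell)$. Adding the two inequalities shows that the tour
\[
(v_{\ell+1}\dots v_i)\,(v_{j+1}\dots v_\ell)\,(v_{k+1}\dots v_j)\,(v_{i+1}\dots v_k)
\]
is longer, a contradiction.
\end{proof}

This proof only used (i) and (ii). We can now dispose of degenerate inputs.

\begin{lemma}\label{lem:perturb}
Given $P=\{p_1,\dots,p_n\}$, one can compute in polynomial time a set $P'=\{p'_1,\dots,p'_n\}$ in general position such that some longest tour of $P$ is tame when drawn on $P'$.
\end{lemma}

\begin{proof}
Choose integer points $q_1,\dots,q_n$ satisfying (i)--(iii). This can be done greedily, as each new point has to avoid polynomially many lines. Let $P_\varepsilon$ consist of the points $(1-\varepsilon)p_i+\varepsilon q_i$. Conditions (i)--(iii) say that polynomially many determinants are non-zero. These are polynomials in $\varepsilon$ of bounded degree which do not vanish at $1$. Cauchy's bound gives a rational $\varepsilon_0>0$ of polynomial size such that none of them has a root in $(0,\varepsilon_0]$. On this interval the orientations of triples, and hence the clashes, do not change.

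Some tour $T$ is longest on $P_\varepsilon$ for a sequence of values $\varepsilon\to0$. It is longest on $P$ by continuity, and tame on $P_{\varepsilon_0}$ by the previous proof. Finally, a shear $(x,y)\mapsto(x,y+\kappa x)$ preserves clashes and (i)--(iii), and ensures (iv) for all but polynomially many $\kappa$.
\end{proof}

\section{Algorithm for \mtsp in the plane}\label{sec:algo}

By Lemma~\ref{lem:perturb}, it is enough to solve the following task. We are given $P$ in general position and arbitrary edge weights, and we must find a tour at least as heavy as every tame tour. We fix a tame tour $T$, unknown to the algorithm, and we set $k:=\lceil\log n\rceil$ and $b:=\sqrt{n\log n}$.

\paragraph*{Blocks.}
A \emph{trace} is the set of points of $P$ lying in the intersection of at most three half-planes. A \emph{patch} is a set of at most $k$ points which is the difference of two traces. Half-planes cut $O(n^2)$ subsets out of $P$, so there are $O(n^{12})$ patches and we can list them in polynomial time. We sort the edges of $T$ by the angle of their upward ray, and call this the \emph{slope order}.

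\begin{lemma}\label{lem:blocks}
The slope order can be cut into $O(n/k)$ intervals, called \emph{blocks}, such that the endpoints of the edges of each block are covered by six patches.
\end{lemma}

\begin{proof}
Color the clash graph with three colors. Separating upward from downward rays, we get six families of pairwise disjoint rays. We cut each family into $O(n/k)$ intervals, each having its apexes in one patch. Making all these cuts in the slope order then proves the lemma. By symmetry, consider a family $R$ of upward rays.

We build recursively a binary tree with node set $P$, which is a variant of the Cartesian tree. A \emph{region} is the set of points strictly above some height $h$ and strictly between two rays of $R$ whose apexes have height at most $h$. Any of these three constraints may be absent, and we start with the whole plane. In a region $W$ which meets $P$, we take as root the lowest point $p$ of $P\cap W$. If $p$ is not an apex of $R$, we recurse on the part of $W$ above $p$. Otherwise the ray of $R$ from $p$ stays in $W$, by disjointness, and contains no other point of $P$. It splits the part of $W$ above $p$ into a left and a right region, and we recurse on both.

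The set $D(p)$ formed by $p$ and its descendants is $P\cap W$, so it is a trace. An in-order traversal lists the rays of $R$ from left to right at infinity. Hence the rays with apex in $D(p)$ form an interval of $R$.

As long as possible, mark a deepest node whose remaining subtree has more than $k$ nodes, and set this subtree aside. This marks at most $n/k$ nodes. Close the marked set under lowest common ancestors, which at most doubles it. Deleting the marked nodes from the tree leaves $O(n/k)$ components of size at most $k$. At most one marked node has its parent in a given component, since otherwise the component would contain the lowest common ancestor of two marked nodes. Thus a component is of the form $D(p)$ or $D(p)\setminus D(q)$. It is a patch, and its rays form at most two intervals. Each marked node is a patch by itself.
\end{proof}

\paragraph*{The block graph.}
For a set $X$ of edges, the \emph{corners} of $X$ are the apexes and the crossing points of its rays. From each corner, draw a horizontal \emph{cut} to the left and one to the right, up to the first ray of $X$ or to infinity. The rays and the cuts divide the plane into open convex trapezoids, possibly degenerate or unbounded, that we call the \emph{cells} of $X$.

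If $X\subseteq T$, tameness implies that there are $O(|X|)$ corners and $O(|X|+1)$ cells. By general position, a point of $P$ which is not an endpoint of $X$ lies in a cell of $X$. We say that a ray \emph{touches} a cell if it meets its closure. A cell of $T$ is touched by at most six rays of $T$: two sides, two rays through the corner on its top, and two through the corner on its bottom.

Two edges of $T$ are \emph{neighbors} if they have rays touching a common cell of $T$. In particular, consecutive edges of $T$ are neighbors. The \emph{block graph} $G$ has the blocks as vertices, and joins two blocks when they contain edges which are neighbors.

\begin{lemma}\label{lem:pw}
The graph $G$ has pathwidth $O(\sqrt{n/k})$.
\end{lemma}

\begin{proof}
Let $B_1,\dots,B_N$ be the blocks in slope order. The \emph{half-blocks} $B_i^+$ and $B_i^-$ are the sets of upward and downward rays of $B_i$. Choose a center in each cell of $T$, and join it to each ray touching the cell by a segment, called a \emph{spoke}, which lies in the cell except for its last point.

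Take a disk containing all corners and spokes, and so large that the rays leave it in the cyclic order of their directions. We truncate the rays to this disk. The half-blocks occupy disjoint arcs of its boundary, in the cyclic order
\begin{equation}\label{eq:order}
B_1^+,\dots,B_N^+,B_1^-,\dots,B_N^-.
\end{equation}
Let $G_0$ be the graph on the half-blocks in which two of them are adjacent if they have rays touching a common cell. For each edge $f$ of $G_0$, fix such a cell and two such rays, the \emph{witnesses} of $f$. The two rays and their spokes in that cell contain a curve $\gamma_f$ joining the arcs of the two ends of $f$.

\begin{claim}
The graph $G_0$ has $O(N)$ edges.
\end{claim}

\begin{proof}
The rays of two distinct edges give at most one intersecting pair. So we can orient the intersection graph of the rays with out-degrees at most $2$. A \emph{blocker} of $f$ is a half-block, other than the ends of $f$, which contains either a ray touching the witness cell of $f$ or an out-neighbor of a witness ray of $f$. There are at most $8$ blockers.

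Select each half-block independently with probability $1/2$. Keep $f$ if both of its ends and none of its blockers are selected. This has probability at least $2^{-10}$.

Suppose that $f$ and $f'$ have four distinct ends and that $\gamma_f$ meets $\gamma_{f'}$. Then they have the same witness cell, or a witness ray of $f$ meets one of $f'$. In both cases, an end of one is a blocker of the other, so they are not both kept. It follows that the ends of two kept edges never interleave in \eqref{eq:order}. The kept edges thus form an outerplanar graph, and there are at most $4N$ of them. Taking expectations, $|E(G_0)|\le2^{12}N$.
\end{proof}

Consider the $2N$ arcs, the witness rays, and the spokes used by the curves $\gamma_f$. There are $O(N)$ witness rays, so by tameness they have $O(N)$ intersections. The whole figure is therefore a plane graph with $O(N)$ vertices. Contract each arc to a point, and identify the points of $B_i^+$ and $B_i^-$ for every $i$. By \eqref{eq:order}, this amounts to identifying antipodal points of the boundary. The resulting graph $\Gamma$ embeds in the projective plane and has pathwidth $O(\sqrt N)$.

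Let $\Gamma_i$ consist of the point of $B_i$, the witness rays of $B_i$, and the spokes used with these rays. This is a connected subgraph of $\Gamma$. If $B_i$ and $B_j$ are adjacent in $G$, then $\Gamma_i$ and $\Gamma_j$ share a center. Each vertex of $\Gamma$ lies in at most six of these subgraphs. In a path decomposition of $\Gamma$, replace each vertex by the blocks $B_i$ such that $\Gamma_i$ contains it. We get a path decomposition of $G$ of width $O(\sqrt N)$.
\end{proof}

The next lemma lets us describe the two sides of a separator with one bit per cell.

\begin{lemma}\label{lem:sides}
Let $\mathcal B$ be a set of blocks and let $X$ be their union. Let $p,q\in P$ lie in the same cell $\Delta$ of $X$. Then the edges of $T$ at $p$ and at $q$ all belong to blocks of a single component of $G-\mathcal B$.
\end{lemma}

\begin{proof}
Walk inside $\Delta$ from a cell of $T$ whose closure contains $p$ to one whose closure contains $q$, crossing the rays and cuts of $T$ one at a time. We claim that any two consecutive cells on this walk are touched by a common ray of $T\setminus X$.

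If we cross a ray, this ray touches both cells, and it is not a ray of $X$ since it meets $\Delta$. If we cross a cut issued from a corner $w$, then $w$ is in the closure of both cells. It is not a corner of $X$, for otherwise the cut would be contained in a cut of $X$ and would miss $\Delta$. Hence some ray through $w$ belongs to $T\setminus X$.

The edges at $p$ and at $q$ are not in $X$, and their rays touch the first and the last cell, respectively. So they are linked by a sequence of edges of $T\setminus X$ in which consecutive terms are equal or neighbors.
\end{proof}

\paragraph*{Listing the states.}
The \emph{degree function} of a set of edges maps each point of $P$ to its degree in this set.

\begin{lemma}\label{lem:states}
From $P$ alone, one can compute in time $2^{O(b)}$ a family $\mathcal D$ of functions $P\to\{0,1,2\}$, each taking the value $1$ at $O(b)$ points, with the following property. The edges of every tame tour can be ordered so that the degree function of each prefix is in $\mathcal D$.
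\end{lemma}

\begin{proof}
Let $w=O(\sqrt{n/k})$ be the bound on the size of the bags given by Lemma~\ref{lem:pw}. We make the following choices in all possible ways.
\begin{enumerate}
\item Choose a union $S$ of at most $6w$ patches. There are $n^{O(w)}=2^{O(b)}$ choices, and $|S|\le6wk=O(b)$.
\item Choose three clash-free sets of edges on $S$, and let $X$ be their union. Discard $X$ if it has more than $2|X|$ clashing pairs. As clash-free sets are matchings, a surviving $X$ has $O(b)$ edges and $O(b)$ cells.
\item Give a value in $\{0,1,2\}$ to each endpoint of $X$, and a value in $\{0,2\}$ to each cell of $X$. The other points of $P$ inherit the value of their cell. Add the resulting function to $\mathcal D$.
\end{enumerate}
To count the choices in step 2, draw each edge on $S$ as the arc of directions of its needle, taking the lower endpoint as the tail. This is a drawing on the sphere of a simple graph with $2|S|$ vertices, in which clash-free sets are crossing-free. By Theorem~\ref{thm:acns} there are $2^{O(b)}$ such sets. They are closed under taking subsets, so we can list them by backtracking. The total time is $2^{O(b)}$.

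Now take a path decomposition of the block graph of $T$ with bags of size at most $w$. Order the blocks by their first bag, and list the edges block after block. Consider a non-empty prefix $F$. Let $\mathcal B$ be the first bag containing the block of its last edge, and let $X$ be the union of $\mathcal B$. By Lemma~\ref{lem:blocks} and tameness, $X$ is produced in step 2.

A block outside $\mathcal B$ either appears only before $\mathcal B$ and is contained in $F$, or appears only after $\mathcal B$ and is disjoint from $F$. No edge of $G$ joins these two kinds of blocks. By Lemma~\ref{lem:sides}, the points in a cell of $X$ all have degree $2$ in $F$ or all have degree $0$. So the degree function of $F$ is produced in step 3. The zero function is produced as well.
\end{proof}

It remains to deal with connectivity. We use the rank-based method of Bodlaender \emph{et al.}~\cite{BCKN}, and include the argument for completeness.

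\thmalgo*

\begin{proof}
Let $F$ be a non-empty forest with degree function $d\in\mathcal D$. It is a union of paths whose ends form the set $W:=d^{-1}(1)$. Fix $w_0\in W$, depending only on $d$. Let $\chi(F)$ be the vector over $\mathbb F_2$, indexed by the sets $Z$ with $w_0\in Z\subseteq W$, whose entry is $1$ when no path of $F$ has exactly one end in $Z$.

Let $R$ be a forest with degree function $2-d$, and define $\chi(R)$ in the same way. The multigraph $F+R$ is $2$-regular, and each of its cycles meets $W$. If it has $c$ cycles, then $\chi(F)\cdot\chi(R)=2^{c-1}\bmod 2$. Hence $F+R$ is a tour if and only if $\chi(F)\cdot\chi(R)=1$.

We compute a list $\mathcal A(d)$ of forests for every $d\in\mathcal D$, by increasing sum of $d$, starting from $\mathcal A(0)=\{\emptyset\}$. The \emph{candidates} for $d$ are the forests with degree function $d$ obtained by adding one edge to a forest of an earlier list. We scan them by non-increasing weight, and keep a candidate when its vector is not spanned by the vectors of those already kept. The vectors have dimension $2^{O(b)}$, so all lists are computed in time $2^{O(b)}$. Finally we close each listed Hamiltonian path into a tour, and return the heaviest one.

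Let $e_1,\dots,e_n$ be the order on $T$ given by Lemma~\ref{lem:states}, and let $R_i:=\{e_{i+1},\dots,e_n\}$. We show by induction on $i\le n-1$ that there is a listed forest $F_i$ such that $F_i+R_i$ is a tour at least as heavy as $T$. This holds for $i=0$. Given $F_{i-1}$, the forest $F:=F_{i-1}+e_i$ has the same degree function as $\{e_1,\dots,e_i\}$, so it is a candidate. Its vector is a sum of vectors of kept forests, each at least as heavy as $F$. Since $\chi(F)\cdot\chi(R_i)=1$, one of these forests also has product $1$ with $\chi(R_i)$, and we take it as $F_i$. The case $i=n-1$ shows that the output is at least as heavy as $T$.

We apply this to the set $P'$ of Lemma~\ref{lem:perturb}, with the distances of the original input as weights.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

We first show that Euclidean distances can simulate a combinatorial problem on levels. We then turn a formula into a small \emph{wall} of local constraints, and finally express the wall in the problem on levels.

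\paragraph*{Layered instances.}
In a \emph{layered instance}, each \emph{node} $v$ has an integer \emph{level} $i_v$, a prescribed degree in $\{2,4\}$, a rational \emph{position} $x_v$, and rational left and right \emph{prices} $a_v$ and $b_v$. If $i_v=i_u+1$, the edge $uv$ has cost
\[
c(u,v):=b_u+a_v-2x_ux_v .
\]
A \emph{solution} is a connected multigraph on the nodes, with the prescribed degrees, whose edges all join consecutive levels. Its cost is the sum of the costs of its edges. We let $n$ be half the sum of the degrees.

As in the three-dimensional reduction of~\cite{BFJTWW}, we place the cities in two distant clusters and encode the instance in lower-order terms of the distances.

\begin{lemma}\label{lem:realize}
Consider a layered instance and a rational $C$. Let the integer $U\ge n$ bound the absolute values of $C$ and of all levels, positions and prices. Suppose that either some solution costs at most $C$, or no solution costs less than $C+1/U$. In time polynomial in $U$ and in the input size, one can compute a number $L$ and $n$ distinct points with integer coordinates bounded by $U^{O(1)}$, whose longest tour has length at least $L+1$ in the first case and at most $L$ in the second.
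\end{lemma}

\begin{proof}
Replace each node of degree $4$ by two copies. By Euler's theorem, solutions correspond to tours on the $n$ resulting cities which only join consecutive levels. Let $N$ be a large constant times $U^6$, and set
\[
\sigma_v:=(-1)^{i_v},\qquad s_v:=N+\sigma_vx_v,\qquad y_v:=i_v+\frac{a_v-b_v}{16N^2},\qquad p_v:=\frac{\sigma_v}{s_v}\,(N^2,\,y_v).
\]
Suppose that $\sigma_u\ne\sigma_v$. Then $p_u-p_v=\pm(A,B)$, where $A=N^2(1/s_u+1/s_v)=\Theta(N)$ and $B=y_u/s_u+y_v/s_v=O(U/N)$. We have $\sqrt{A^2+B^2}=A+B^2/(2A)+O(B^4/A^3)$ and
\[
\frac{B^2}{1/s_u+1/s_v}=\frac{y_u^2}{s_u}+\frac{y_v^2}{s_v}-\frac{(y_u-y_v)^2}{s_u+s_v}.
\]
With $r_v:=(16N^7+8N^3y_v^2)/s_v$, this gives
\[
16N^5|p_up_v|=r_u+r_v-Q(u,v)+O(U^4/N^2),\qquad\text{where } Q(u,v):=\frac{8N^3(y_u-y_v)^2}{s_u+s_v}.
\]
Let $\pi_v:=2N^2-2N\sigma_vx_v+x_v^2-(a_v+b_v)/2$. For any two cities, define the \emph{deficit}
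\[
\delta(u,v):=(r_u-\pi_u)+(r_v-\pi_v)-16N^5|p_up_v|.
\]
There are three cases.
\begin{itemize}
\item Suppose that $i_v=i_u+1$. Write $\xi:=\sigma_ux_u+\sigma_vx_v$, so that $s_u+s_v=2N+\xi$ and $\xi^2=(x_u-x_v)^2$. Up to an error $O(U^3/N)$, the quantity $Q(u,v)$ equals
\[
4N^2-2N\xi+\xi^2+\tfrac12(a_v-b_v)-\tfrac12(a_u-b_u)=\pi_u+\pi_v+c(u,v).
\]
Hence $\delta(u,v)=c(u,v)+O(U^4/N)$.
\item If $|i_u-i_v|$ is odd and at least $3$, then $Q(u,v)\ge32N^2$ and $\pi_u+\pi_v\le5N^2$. Hence $\delta(u,v)\ge N^2$.
\item If $\sigma_u=\sigma_v$, then $|p_up_v|=O(U)$ while $r_u,r_v\ge N^6$. Again $\delta(u,v)\ge N^2$.
\end{itemize}
All costs $c(u,v)$ are $O(U^2)$. So in the first case of the statement some tour has total deficit at most $C+1/(4U)$, and in the second every tour has total deficit at least $C+3/(4U)$.

The total deficit of a tour is $2\sum_v(r_v-\pi_v)$ minus $16N^5$ times its length. After scaling the points by $16N^6$, the two cases are thus separated by a known interval of lengths of width $N/(2U)$. Move the points to distinct integer points, each by a distance $O(n)$. This changes the length of a tour by $O(n^2)$, and we take for $L$ the middle of the interval.
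\end{proof}

Each price is used between only one pair of consecutive levels. Once the positions are fixed, we may therefore choose the prices for each such pair independently. A bipartite graph between two levels is \emph{non-crossing} if it has no edges $uv$ and $u'v'$ with $x_u<x_{u'}$ and $x_v>x_{v'}$. The next lemma is essentially the dual form of the north-west corner rule for Monge matrices~\cite{Hoffman}.

\begin{lemma}\label{lem:prices}
Consider two consecutive levels with at most $n$ nodes in total, each level having distinct positions in $\{1,\dots,n\}$. Let $H$ be a non-crossing graph between them. One can compute prices of absolute value $O(n^3)$ such that the edges of $H$ cost $0$ and all other pairs cost at least $1/n$.
\end{lemma}

\begin{proof}
View the pairs as entries $(i,j)$ of a matrix whose rows and columns are sorted by position. Extend $H$ to a monotone staircase $H^+$ from the first entry to the last. As a graph, $H^+$ is a spanning tree, so prices can give its edges any prescribed costs.

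Prescribe first the cost $0$ on all of $H^+$. The difference $c(i,j)-c(i,j-1)$ drops by at least $2$ when $i$ increases by one, and it vanishes in the row where the staircase steps from column $j-1$ to column $j$. So, along a row, the cost grows by at least $2$ with each step away from the staircase.

Now prescribe the cost $1/n$ on $H^+\setminus H$, and still $0$ on $H$. The cost of a pair changes by an alternating sum along a path of $H^+$, thus by less than $1$.
\end{proof}

\paragraph*{Walls.}
A \emph{wall} is a sequence of \emph{columns}, each of which is a vertical stack of \emph{bricks}. There is a \emph{joint} between any two consecutive bricks of a column, and one at each end of the column. Bricks of consecutive columns are connected by \emph{wires}, which do not cross. A brick has at most two wires on each side, and there is at least one wire between any two consecutive columns. Joints and wires carry bits, and each brick imposes an arbitrary relation on the bits of its wires and of its two joints.

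A brick is \emph{plain} if it forces both of its joints to be $0$. A \emph{gauge} is a stack of $2K+1$ bricks, with joints $j_0,\dots,j_{2K+1}$, whose relations impose
\[
j_0=j_{2K+1}=0\qquad\text{and}\qquad j_1=j_2\ge j_3=j_4\ge\dots\ge j_{2K-1}=j_{2K}.
\]
For $1\le i\le K$, the brick between $j_{2i}$ and $j_{2i+1}$ has one wire on its left, which it forces to equal $j_{2i}$. A gauge has no other wire. Its \emph{value} is $s:=j_2+j_4+\dots+j_{2K}$, so that $j_{2i}=1$ exactly when $s\ge i$.

We require that each column either is made of plain bricks, or is a \emph{lift}, made of two gauges and plain bricks. No two lifts are consecutive. The wall is \emph{satisfiable} if some choice of bits satisfies all the bricks and gives equal values to the two gauges of each lift.

The next lemma packs logarithmically many constraints into one number. This idea is familiar from lower bounds for integer programs with few constraints~\cite{KPW}.

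\begin{lemma}\label{lem:wall}
A 3-SAT formula with $m$ clauses can be turned in polynomial time into an equisatisfiable wall with $O(m^2/\log m)$ bricks.
\end{lemma}

\begin{proof}
A plain brick can create a free or constant bit, forward, copy or discard a bit, swap two bits, evaluate a binary gate, or require a bit to be $1$. Let $w$ be an integer and $K:=2^w$. An \emph{encoder} is an arrangement of plain bricks which reads a $w$-bit number $s$ and outputs, for $i=1,\dots,K$, whether $s\ge i$. Performing one operation per column, we get an encoder with $K^c$ columns and at most $K^c$ bricks per column, for an absolute constant $c$. We assume that $m$ is large and take $w:=\lfloor(\log_2m)/(2c)\rfloor$. An encoder then has at most $\sqrt m$ columns and $m$ bricks.

Give each occurrence of a variable its own bit, and require consecutive occurrences of the same variable to be equal. There are at most $3m$ equalities, and each bit is in at most two of them. Split the clauses into $g=\lceil m^{1/3}\rceil$ groups of size $O(m^{2/3})$. For each pair of groups, possibly equal, divide the equalities between them into \emph{packets} of size $w$, padding the last one with equalities $0=0$. The number of packets is $R=O(m/w+g^2)=O(m/\log m)$. Each packet asks that two $w$-bit words be equal, and each word is taken from a single group. The words of a group have total length $O(m^{2/3}+gw)=O(m^{2/3})$.

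Give each group a horizontal band of the wall. In $O(1)$ columns, we create the bits, check the clauses, and make the necessary copies. In $O(m^{2/3})$ more columns, odd--even transposition sort arranges the bits of each band into its words. All these columns have $O(m)$ bricks. Let $t_0$ be the last of them.

For $\rho=1,\dots,R$, column $t_0+K^c+2\rho$ is a lift which checks the $\rho$-th packet. Each word of this packet is forwarded up to the $K^c$ columns preceding the lift. There it goes through its own encoder, whose outputs enter one of the two gauges. The words keep their vertical order, so no wires cross. We also forward one dummy wire along the bottom of the wall.

The wall is satisfiable if and only if the formula is. It has $O(m/\log m)$ columns, each with $O(m)$ bricks outside the encoders, and the encoders have at most $2Rm$ bricks in total.
\end{proof}

\thmlower*

\begin{proof}
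We turn the wall of Lemma~\ref{lem:wall} into a layered instance with $O(1)$ nodes per brick. Each column becomes a graph drawn without crossings on a constant number of levels. Before the first column, between any two consecutive columns, and after the last one, we insert one more level, called a \emph{bus}.

\medskip\noindent\emph{A formula for each brick.}
Picture a brick as a square. Put one variable on its top side and one on its bottom side, for the joints. For each wire of the brick, put \emph{two} consecutive variables on the corresponding vertical side. Write a CNF formula which says that the two variables of each wire are equal and that the relation of the brick holds. Using auxiliary variables and Lichtenstein's crossover gadget~\cite{Lichtenstein}, we may assume that its variable--clause incidence graph is drawn in the square without crossings.

A \emph{link} is a clause $y\vee\bar y\vee z\vee\bar z$. We add links inside faces until the links connect all variables. This is possible because variables which are consecutive around a clause share a face, and distinct components can be joined through a face. Consecutive bricks of a column share the variable of their common joint. For now, the variables at the two ends of a wire are unrelated.

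\medskip\noindent\emph{Tracks and rings.}
Replace each variable by an oriented curve, its \emph{track}.
\begin{itemize}
\item The track of a joint is the horizontal side of the square. It is oriented from left to right, except in the lower gauge of each lift, where it is oriented from right to left.
\item The track of a wire variable is a small arc with both ends on the vertical side. Its orientation is chosen later.
\item The track of an auxiliary variable is a small closed curve, oriented arbitrarily.
\end{itemize}
Replace each clause by a closed curve, its \emph{ring}, with a thin finger along each of its incidence edges. We take all the curves disjoint and polygonal, with rational vertices and no vertical segment. We arrange that, for each occurrence of a variable in a clause, the track and the ring run next to each other along a horizontal stretch.

There are finitely many kinds of bricks. We can thus scale all squares to a common constant even width, so that all vertices have integer abscissas and all stretches are as long as we need. The vertical lines with integer abscissa are the levels of the column, and we put a node wherever a curve meets a level. The nodes of the first and last levels are the ends of tracks. We call them \emph{ports}.

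We now say how many times each edge should be used when the variables take given values. Ring edges are used once. On the track of a variable $z$, an edge going from an even to an odd abscissa is used $2+z$ times, and any other edge is used $2-z$ times.

For each occurrence of $z$, we modify this picture as follows. Pick four consecutive nodes $h,u,v,h'$ of the track in the corresponding stretch, and identify $uv$ with the parallel edge of the ring.
\begin{itemize}
\item For a positive occurrence, pick them so that $hu,uv,vh'$ had multiplicities $(2+z,\,2-z,\,2+z)$. Change these to $(z,\,1-z,\,z)$, and add two \emph{bypasses}.
\item For a negative occurrence, pick them so that the multiplicities were $(2-z,\,2+z,\,2-z)$. Change these to $(1-z,\,z,\,1-z)$, and add one bypass.
\end{itemize}
A bypass is a new path from $h$ to $h'$, with at least three inner nodes, whose edges are used once. It is drawn next to the track, on the side opposite to the ring: it leaves $h$ away from $h'$, turns back after one or two levels, and follows the track to $h'$. Two bypasses are nested. Since the stretches are long, these modifications can be kept apart from each other and create no crossing.

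The nodes of the rings, including $u$ and $v$, and the inner nodes of the bypasses get prescribed degree $2$. All the other nodes of the tracks, including the ports, get degree $4$. The multiplicities above meet these degrees at every node but the ports. The initial port of the track of $z$ still needs $2-z$ edges and its final port needs $2+z$ edges. These edges have to go to a bus.

\begin{claim}\label{clm:column}
Suppose that, inside a column, a solution only uses edges of the graph just described. Then its multiplicities there come from a Boolean assignment which satisfies the formulas of the column. Conversely, every such assignment gives a connected multigraph on the nodes of the column.
\end{claim}

\begin{proof}
Consider a bypass, or the part of a ring between two consecutive identified edges. It has at least three inner nodes, all of degree $2$, so its multiplicities alternate between some $\mu$ and $2-\mu$. If $\mu\ne1$, two inner nodes are joined by a double edge and form a component. Hence $\mu=1$.

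The degree equations along a track now leave one integer parameter $z$, and the multiplicities are as described. Every variable occurs in a link, so both $z$ and $1-z$ are multiplicities, and $z\in\{0,1\}$. If all the literals of a clause were false, none of its edges $hu$ and $vh'$ would be used, and its ring would be a component.

Conversely, take a satisfying assignment. Thanks to the bypasses, the nodes of degree $4$ of a track are connected. Each ring is broken at the edges $uv$ of its true literals, and each resulting path is attached to tracks at both ends. A link has exactly one true literal on each of its two variables, so it connects their tracks. The links connect all variables of the column.
\end{proof}

\noindent\emph{Buses.}
Consider a bus with $q$ ports in the adjacent levels. It gets $q$ nodes of degree $2$, with prices $0$ and positions $\tau,2\tau,\dots,q\tau$, for a small $\tau>0$ fixed below.

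Since wires do not cross, we can give the ports positions $1,\dots,Y$, increasing from bottom to top on each side, as follows. The port of a joint has a position to itself. A wire occupies four consecutive positions, each of which holds one port from each side. Let $z$ and $z'$ be the values of a wire on the left and on the right of the bus. We orient its four tracks so that, in order, its ports need
\[
(2+z,\ 2-z,\ 2-z,\ 2+z)\quad\text{and}\quad(2-z',\ 2+z',\ 2+z',\ 2-z')
\]
edges, on the left and on the right respectively.

\begin{claim}\label{clm:bus}
One can compute prices for the ports towards the bus, and a number $C_0$, all of them fixed multiples of $\tau$ with polynomially bounded coefficients, such that the following holds for all assignments satisfying the formulas of the adjacent columns. The missing degrees can be supplied by edges to the bus if and only if the two gauges of the adjacent lift, if there is one, have the same value. In that case, the minimum cost of these edges is
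\[
C_0+2\tau\sum_{\text{wires}}|z-z'|.
\]
\end{claim}

\begin{proof}
The ports must need exactly $2q$ edges in total. The eight ports of a wire need $16$ edges, and the port of a joint carrying $0$ needs two. At most one adjacent column is a lift. If its gauges have values $s$ and $s'$, the total is $2q\pm2(s-s')$. This proves the first assertion. From now on $s=s'$, and $s=0$ if there is no lift.

Ignore the prices for a moment. List the positions of the ports as $x_1\le\dots\le x_{2q}$, repeating each port as many times as it needs edges. By the rearrangement inequality, the minimum cost is $-2\tau\sum_h\lceil h/2\rceil x_h$. Let $\Phi(y)$ be the number of indices $h$ with $x_h\le y$, and let $f(j):=\sum_{h=1}^{j}\lceil h/2\rceil$. The minimum cost can be rewritten as
\[
2\tau\sum_{y=1}^{Y}f(\Phi(y))-2\tau(Y+1)f(2q).
\]
Consider a wire at positions $y+1,\dots,y+4$, and let $d:=z-z'$ and $\varphi:=\Phi(y)$. The number $\varphi$ depends on the assignment only through $s$. It is even, because the joints carrying $1$ come in pairs with no wire between them. On the wire, $\Phi$ takes the values
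\[
\varphi+4+d,\qquad\varphi+8,\qquad\varphi+12-d,\qquad\varphi+16.
\]
For even $j$ and $d\in\{-1,0,1\}$, we have $f(j+d)=f(j)+(j+1)d/2+|d|/2$. Compared with $d=0$, the wire therefore adds
\[
\tfrac12(\varphi+5)d-\tfrac12(\varphi+13)d+|d|=|d|-4d
\]
to the sum. The point of the construction is that this does not depend on $\varphi$. The minimum cost is thus
\[
2\tau\Big(\psi(s)+\sum_{\text{wires}}\big(|z-z'|-4z+4z'\big)\Big)
\]
for a function $\psi$ that we can compute, with polynomially bounded values.

In terms of the joints of one gauge, $\psi(s)=\psi(0)+\sum_{i}(\psi(i)-\psi(i-1))\,j_{2i}$. So, apart from the terms $|z-z'|$, the cost is an affine function of the variables. Each variable $\zeta$ involved has a port with $2\pm\zeta$ edges to the bus, and a suitable price on this port cancels the term in $\zeta$ up to a constant. Prices do not affect which choice of edges is best, since the number of edges at each port is fixed by the assignment.
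\end{proof}

\noindent\emph{Putting things together.}
On the inner levels of the columns, we number the nodes from bottom to top and use these numbers as positions. Between consecutive levels of a column, we set the prices by Lemma~\ref{lem:prices}. Let $C$ be the sum of the numbers $C_0$ over all buses. We choose $\tau\le1/(4n)$, with $1/\tau$ polynomial in $n$, so small that $|C|\le1/(4n)$ and that the bus edges of any solution have total cost at most $1/(4n)$ in absolute value.

Suppose that some solution costs less than $C+2\tau\le3/(4n)$. Inside the columns, it cannot use a pair of cost $1/n$ or more. By Claim~\ref{clm:column}, it defines an assignment satisfying all the formulas. By Claim~\ref{clm:bus}, the gauges of each lift agree, and so do the two ends of each wire. Hence the wall is satisfiable.

Conversely, suppose that the wall is satisfiable. The two claims give a multigraph of cost $C$ with the prescribed degrees, in which each column is connected and each bus node is attached to a port. It remains to connect consecutive columns. Take a wire between them and its first position. As $\varphi$ is even, the four edges needed at this position go to two bus nodes, and may be distributed among them freely. Both ports need at least one edge, so one of these nodes can be joined to both. We obtain a solution of cost $C$.

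The instance has $n=O(m^2/\log m)$, and Lemma~\ref{lem:realize} applies with $U$ polynomial in $n$. This completes the reduction. Since $\sqrt{n\log n}=O(m)$, an algorithm running in time $2^{o(\sqrt{n\log n})}$ would solve 3-SAT in time $2^{o(m)}$.
\end{proof}

\section{Remarks and further directions}\label{sec:remarks}

Theorem~\ref{thm:algo} holds for every norm of the plane, given the distances. Indeed, for any norm, the diagonals of a convex quadrilateral are together at least as long as two opposite sides. In Theorem~\ref{thm:outer} and Lemma~\ref{lem:perturb}, it is then enough to pick, among the longest tours, one of maximum Euclidean length. Section~\ref{sec:algo} works with arbitrary weights. The lower bound does depend on the norm, since polygonal norms are tractable~\cite{BFJTWW}.

\begin{problem}
For which norms of the plane does Theorem~\ref{thm:lower} hold?
\end{problem}

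Our dynamic program stores $2^{O(\sqrt{n\log n})}$ forests, both because it sweeps a path decomposition and because of the way it handles connectivity.

\begin{problem}
Can the running time of Theorem~\ref{thm:algo} be achieved in polynomial space?
\end{problem}

Lemma~\ref{lem:blocks} is the step which saves a factor $\sqrt{\log n}$ over a plain enumeration of separators. Its proof uses the fact that rays go to infinity, and we do not know of a substitute for segments.

\begin{problem}
Given $n$ points of the plane and arbitrary edge weights, can a heaviest non-crossing tour be found in time $2^{O(\sqrt{n\log n})}$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ACNS} M.~Ajtai, V.~Chv\'atal, M.~M. Newborn, and E.~Szemer\'edi. Crossing-free subgraphs. \emph{Annals of Discrete Mathematics}, 12:9--12, 1982.

\bibitem{AST} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 3:801--808, 1990.

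\bibitem{Barvinok} A.~Barvinok. Two algorithmic results for the traveling salesman problem. \emph{Math. Oper. Res.}, 21:65--84, 1996.

\bibitem{BFJTWW} A.~Barvinok, S.~P. Fekete, D.~S. Johnson, A.~Tamir, G.~J. Woeginger, and R.~Woodroofe. The geometric maximum traveling salesman problem. \emph{J. ACM}, 50:641--664, 2003. arXiv:cs/0204024.

\bibitem{BBKK} M.~de Berg, H.~L. Bodlaender, S.~Kisfaludi-Bak, and S.~Kolay. An ETH-tight exact algorithm for Euclidean TSP. In \emph{FOCS}, 2018. arXiv:1807.06933.

\bibitem{framework} M.~de Berg, H.~L. Bodlaender, S.~Kisfaludi-Bak, D.~Marx, and T.~C. van der Zanden. A framework for ETH-tight algorithms and lower bounds in geometric intersection graphs. In \emph{STOC}, 2018. arXiv:1803.10633.

\bibitem{BCKN} H.~L. Bodlaender, M.~Cygan, S.~Kratsch, and J.~Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. \emph{Inform. and Comput.}, 243:86--111, 2015.

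\bibitem{BBBCT} M.~Bonamy, \'E.~Bonnet, N.~Bousquet, P.~Charbit, and S.~Thomass\'e. EPTAS for Max Clique on disks and unit balls. In \emph{FOCS}, 2018. arXiv:1803.01822.

\bibitem{TOPP} E.~D. Demaine, J.~S.~B. Mitchell, and J.~O'Rourke, editors. \emph{The Open Problems Project}, Problem~49: Planar Euclidean Maximum TSP.

\bibitem{HK} M.~Held and R.~M. Karp. A dynamic programming approach to sequencing problems. \emph{J. SIAM}, 10:196--210, 1962.

\bibitem{Hoffman} A.~J. Hoffman. On simple linear programming problems. In \emph{Convexity}, Proc. Sympos. Pure Math.~7, 1963.

\bibitem{HCL} R.~Z. Hwang, R.~C. Chang, and R.~C.~T. Lee. The searching over separators strategy to solve some NP-hard problems in subexponential time. \emph{Algorithmica}, 9:398--423, 1993.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. System Sci.}, 63:512--530, 2001.

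\bibitem{KL} M.~Katchalski and H.~Last. On geometric graphs with no two edges in convex position. \emph{Discrete Comput. Geom.}, 19:399--404, 1998.

\bibitem{KM} P.~N. Klein and D.~Marx. A subexponential parameterized algorithm for Subset TSP on planar graphs. In \emph{SODA}, 2014.

\bibitem{KPW} D.~Knop, M.~Pilipczuk, and M.~Wrochna. Tight complexity lower bounds for integer linear programming with few constraints. In \emph{STACS}, 2019.

\bibitem{Lichtenstein} D.~Lichtenstein. Planar formulae and their uses. \emph{SIAM J. Comput.}, 11:329--343, 1982.

\bibitem{Valtr} P.~Valtr. On geometric graphs with no $k$ pairwise parallel edges. \emph{Discrete Comput. Geom.}, 19:461--469, 1998.

\end{thebibliography}
\end{document}
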